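# Slow modes and macroscopic parameters of Fokker-Planck flows in an arbitrary potential

Claude

*Autonomous unpublished manuscript*

*ABSTRACT*

Tanski showed that the least damped modes of the force-free Fokker-Planck equation obey closed hydrodynamic equations. We construct an exact hydrodynamic sector for every smooth external potential, every friction coefficient $\alpha$ and every dimension. The spectrum with damping rate below $\alpha/2$ is always real. For each $s<1/2$, the modes with rate at most $s\alpha$ are determined by their density, which satisfies an exact closed equation. Every square-integrable flow approaches these modes with relative error at most $e^{-s\alpha t}/(1-2s)$. The threshold and the constant are both sharp, and no spectral gap is needed. Fick's law and the Navier-Stokes stress law hold with remainders bounded explicitly by the Hessian of the potential. We also bound every slow damping rate from both sides. For convex potentials this gives the optimal relaxation rate at low and moderate friction.

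Tanski [1] kept the least damped terms in the spectral decomposition of a force-free Fokker-Planck flow. Their density diffuses, their stresses are those of an isothermal viscous fluid, and their velocity solves the Burgers equation. The sequel [2] adds the next family of modes. Both papers rely on explicit eigenfunctions, which are unavailable for a nonlinear force.

With a force, there is a formal high-friction expansion [3], which has been summed for the harmonic oscillator [4]. Closure on slow modes is developed for other kinetic models in [5]. Hérau, Hitrik and Sjöstrand [6] used velocity reversal to prove that the exponentially small eigenvalues at low temperature are real. The low spectrum at large friction is analysed in [7–9], and similarity to a self-adjoint operator is settled for quadratic potentials in [10]. These spectral results need a small parameter or a quadratic potential. At arbitrary friction, [11, 12] give explicit rates of convergence to equilibrium.

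Here we need no small parameter, and the potential is arbitrary. We take the velocity-reversal form from [6], and the idea of a spectral function on an interval of positive type from Langer, Markus and Matsaev [13]. The new step is to combine this form with the dissipation in inequality (8).

## 1. Introduction

This section fixes notation and lists the known results we use.

Let $U\in C^\infty(\mathbb R^d)$ be real. The Fokker-Planck equation is

$$\partial_t n+v\cdot\nabla_x n-\nabla U\cdot\nabla_v n=\alpha\nabla_v\cdot(vn)+k\Delta_v n. \tag{1}$$

We measure time in units of $1/\alpha$, velocity in $\sqrt{k/\alpha}$, length in $\sqrt{k/\alpha^3}$ and $U$ in $k/\alpha$. Then $\alpha=k=1$, and the viscosity $k/\alpha^2$ of [1] equals 1.

Let $M(v)$ be the standard Gaussian density and put $n=e^{-U}Mh$. Equation (1) becomes

$$\partial_t h+Kh=0,\qquad K=-\Delta_v+v\cdot\nabla_v+T,\qquad T=v\cdot\nabla_x-\nabla U\cdot\nabla_v. \tag{2}$$

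We work in $\mathcal H=L^2(e^{-U}M\,dx\,dv)$, where the weight may have infinite mass. With $\Pi h=\int hM\,dv$, the density, momentum, momentum current and stresses are

$$\rho=e^{-U}\Pi h,\quad \rho u_i=e^{-U}\Pi(v_ih),\quad J_{ij}=e^{-U}\Pi(v_iv_jh),\quad \sigma_{ij}=\rho u_iu_j-J_{ij}. \tag{3}$$

For macroscopic fields we use the norm $\|\rho\|_*^2=\int|\rho|^2e^Udx$.

Let $h_e$ and $h_o$ be the even and odd parts of $h$ in $v$. Put $h_0=\Pi h$ and $h_+=h_e-h_0$. Expansion in Hermite polynomials gives

$$\|\nabla_vh\|^2\ge\|h_o\|^2+2\|h_+\|^2. \tag{4}$$

Let $(Ph)(x,v)=h(x,-v)$ and $[g,h]=\langle Pg,h\rangle$. Thus $[h,h]=\|h_e\|^2-\|h_o\|^2$.

**(a) The semigroup.** For any smooth $U$, the closure of $K$ from $C_c^\infty$ is maximal accretive [14, Proposition 5.5]. Hence $e^{-tK}$ is a contraction semigroup and $K^*=PKP$. The domain $D(K)$ consists of all $h\in\mathcal H$ with $Kh\in\mathcal H$ in the sense of distributions. On it,

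$$\operatorname{Re}\langle Kh,h\rangle=\|\nabla_vh\|^2,\qquad [Kg,h]=[g,Kh]. \tag{5}$$

**(b) Smooth functional calculus.** Write $z=\xi+i\eta$ and $R(z)=(K-z)^{-1}$. Suppose that $R(z)$ exists for $\xi$ in an open interval $I$ and $\eta\ne0$, and is $O(1/|\eta|)$ as $\eta\to0$, locally uniformly in $\xi$. Then for $f\in C_c^\infty(I)$ the limit

$$f(K)=\lim_{\eta\downarrow0}\frac1{2\pi i}\int f(\xi)\,\big(R(\xi+i\eta)-R(\xi-i\eta)\big)\,d\xi \tag{6}$$

exists. The map $f\mapsto f(K)$ is linear and multiplicative, and $Kf(K)=(\lambda f)(K)$. For $f$ supported in a fixed compact set, $\|f(K)\|\le C\|f\|_{C^2}$. This is the Dynkin-Helffer-Sjöstrand calculus [15], whose construction uses the resolvent only near the support of $f$. If $f(K)g=0$ for all $f$ supported in an open subinterval, then $R(z)g$ continues holomorphically across that subinterval [16, §3.1].

**(c) The Gearhart-Prüss theorem** [17]. If $-K$ generates a strongly continuous semigroup on a Hilbert space, and $R(z)$ exists and is uniformly bounded for $\operatorname{Re}z\le s$, then $\|e^{-tK}\|\le Ce^{-st}$.

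**(d) The Smoluchowski operator.** The operator $W=-\Delta+\nabla U\cdot\nabla$ is essentially self-adjoint on $C_c^\infty$ in $\mathcal H_0=L^2(e^{-U}dx)$. If $\nabla^2U\ge-\ell$ with $\ell\ge0$, Bochner's identity gives

$$\|\nabla^2\chi\|^2\le\|W\chi\|^2+\ell\|\nabla\chi\|^2,\qquad\chi\in C_c^\infty. \tag{7}$$

## 2. Spectral decomposition

Since $\|h\|^2=[h,h]+2\|h_o\|^2$, inequality (4) gives

$$\|h\|^2\le[h,h]+2\|\nabla_vh\|^2. \tag{8}$$

Solutions of (2) satisfy $\frac d{dt}\|h\|^2=-2\|\nabla_vh\|^2$. So for $0\le\beta\le1/2$,

$$\frac d{dt}\big(e^{2\beta t}\|h\|^2\big)\le2e^{2\beta t}\big(\beta[h,h]-(1-2\beta)\|\nabla_vh\|^2\big). \tag{9}$$

The integrated form of (9) extends by density to all initial data in $\mathcal H$.

**The resolvent.** Let $\xi<1/2$, $\eta\ne0$ and $g=(K-z)h$. By (5), $[Kh,h]$ is real. Therefore (5) and (8) give

$$(1-2\xi)\|h\|^2\le[h,h]+2\|g\|\|h\|,\qquad \eta\,[h,h]=-\operatorname{Im}[g,h]. \tag{10}$$

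Thus $K-z$ is bounded below, and so is its adjoint $P(K-\bar z)P$. Hence $R(z)$ exists, and (10) yields

$$\|R(z)\|\le\frac{2+1/|\eta|}{1-2\xi},\qquad [R(z)g,R(z)g]\ge-\frac{\|g\|^2}{1-2\xi}. \tag{11}$$

We can now use (b) on $I=(-\infty,1/2)$. By (6) and the resolvent identity,

$$[f(K)g,g]=\lim_{\eta\downarrow0}\frac\eta\pi\int f(\xi)\,[R(z)g,R(z)g]\,d\xi.$$

For $f\ge0$ this limit is nonnegative, by the second bound in (11). A positive distribution is a measure, and $K$ has no negative spectrum. So there is a positive Radon measure $\mu_g$ on $[0,1/2)$ such that

$$[f(K)g,g]=\int f\,d\mu_g,\qquad [f(K)g,f(K)g]=\int|f|^2d\mu_g. \tag{12}$$

**Control of the norm.** Let $0<\beta\le1/2$ and $f\in C_c^\infty(-\infty,\beta)$. The function $h(t)=(e^{-t\lambda}f)(K)g$ solves (2) for all real $t$. The $C^2$ bound in (b) shows that $e^{\beta t}h(t)\to0$ as $t\to-\infty$. Integrating (9) over $(-\infty,0)$ and using (12), we get

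$$\|f(K)g\|^2\le\int\frac{\beta}{\beta-\lambda}\,|f(\lambda)|^2\,d\mu_g(\lambda). \tag{13}$$

**The projection.** Fix $0<s<1/2$ and put $\kappa=1/(1-2s)$. Choose $f_j\in C_c^\infty(I)$ with values in $[0,1]$, equal to 1 on $[0,s]$ and to 0 beyond $s+\varepsilon_j$, where $\varepsilon_j\to0$.

By (13) and dominated convergence, $f_j(K)$ converges strongly to a bounded operator $E=E_s$, which does not depend on the choice of $f_j$. The sequences $f_j^2$ and $f_1f_j$ are also admissible. Hence $E^2=E$ and $f_1(K)E=E$, so $KE$ is bounded. The projection $E$ commutes with the semigroup, and $[Eg,h]=[g,Eh]$.

We call $\mathcal S_s=E\mathcal H$ the *slow subspace*. It grows with $s$. For a real polynomial $F$ and $s<\beta\le1/2$, passing to the limit in (12) and (13) gives

$$[F(K)Eg,Eg]=\int_{[0,s]}F\,d\mu_g,\qquad\|F(K)Eg\|^2\le\int_{[0,s]}\frac{\beta F^2}{\beta-\lambda}\,d\mu_g. \tag{14}$$

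We use three choices of $F$.

- With $F=1$ and $\beta=1/2$, we get $\|Eg\|^2\le\kappa[Eg,Eg]=\kappa[Eg,g]$. In particular $\|E\|\le\kappa$.
- With $F=\lambda$, we get $0\le[Kh,h]\le s[h,h]$ on $\mathcal S_s$.
- With $F=s-\lambda$ and $\beta\downarrow s$, we get

$$\|(s-K)h\|^2\le s\,[(s-K)h,h],\qquad h\in\mathcal S_s. \tag{15}$$

We have proved the following.

**Theorem 1.** *For every smooth $U$, the spectrum of $K$ in $\operatorname{Re}z<1/2$ is real. For $0<s<1/2$ we have $\|E_s\|\le1/(1-2s)$, and on $\mathcal S_s$*

$$(1-2s)\|h\|^2\le[h,h]\le\|h\|^2.$$

*In the scalar product $[\cdot,\cdot]$, the restriction of $K$ to $\mathcal S_s$ is self-adjoint, with spectrum in $[0,s]$.*

## 3. Damping of the discarded terms

Let $\|h\|=1$ and $g(t)=e^{-tK}(1-E)h$. We first show that $B=\sup_{t\ge0}e^{st}\|g(t)\|$ is finite, and then bound it.

Take $s<\beta<1/2$ and $\theta\in C_c^\infty(I)$ equal to 1 on $[0,\beta]$. Split

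$$(1-E)h=(\theta(K)-E)h+(1-\theta(K))h.$$

Applying (13) to $e^{-t\lambda}(\theta-f_j)$ and letting $j\to\infty$ shows that the first part decays as $O(e^{-st})$.

The second part lies in the closed invariant subspace

$$\mathcal F=\{a:\ f(K)a=0\ \text{ for all } f\in C_c^\infty(-\infty,\beta)\}.$$

For $a\in\mathcal F$, the function $R(z)a$ continues holomorphically to $\operatorname{Re}z<\beta$, by (b). The uniform boundedness principle then bounds $R(z)|_{\mathcal F}$ near every real point of this half-plane. These points therefore belong to the resolvent set of $K|_{\mathcal F}$. Together with (11) and accretivity, this bounds the resolvent of $K|_{\mathcal F}$ on $\operatorname{Re}z\le s$. By (c), the second part also decays as $O(e^{-st})$. Hence $B<\infty$.

The symmetry in (5) lets us double the time:

$$[g(t),g(t)]=[g(2t),h]\le Be^{-2st}.$$

Insert this in (9) with $\beta=1/2$ and integrate from 0 to $t$. The result is

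$$e^{2st}\|g(t)\|^2\le e^{-t/\kappa}\|g(0)\|^2+(1-e^{-t/\kappa})\,\kappa B.$$

A Hilbert space projection other than 0 and 1 satisfies $\|1-E\|=\|E\|$. So $\|g(0)\|\le\kappa$ in every case. Thus $B^2\le\max(\kappa^2,\kappa B)$, which gives $B\le\kappa$.

**Theorem 2.** *For every smooth $U$, all $0<s<1/2$, $h\in\mathcal H$ and $t\ge0$,*

$$\|e^{-tK}h-e^{-tK}E_sh\|\le\frac{e^{-st}}{1-2s}\,\|h\|. \tag{16}$$

Both theorems are sharp. For $d=1$ and $U=mx^2/2$ we have $Kx=v$ and $Kv=v-mx$. The eigenvalues on the span of $x$ and $v$ solve $\lambda(1-\lambda)=m$. For $m>1/4$ they are nonreal, with real part exactly $1/2$.

For $m=s(1-s)$, the slow eigenvector is $h=x-v/(1-s)$. On this span, $E$ and $1-E$ have norm $\|h\|^2/[h,h]=1/(1-2s)$. So the constant in (16) cannot be lowered for any $s$.

## 4. Closed equation for density

We now show that the density of a slow flow determines its whole distribution. Let $h\in\mathcal S_s$. Completing the square in (15) gives

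$$\big\|(s-K)h-\tfrac s2Ph\big\|\le\tfrac s2\|h\|.$$

The scalar product of this vector with $h$ therefore has real part at least $-\frac s2\|h\|^2$. By (5), this means

$$\|\nabla_vh\|^2\le s\big(\|h\|^2+\|h_o\|^2\big)\le\tfrac32s\|h\|^2. \tag{17}$$

The last step uses $[h,h]\ge0$, that is, $\|h_o\|\le\|h_e\|$.

Combine (4) with the first inequality in (17) and with $s<1/2$:

$$\|h_o\|^2+2\|h_+\|^2\le\tfrac12\big(\|h_0\|^2+\|h_+\|^2\big)+\|h_o\|^2.$$

Hence $\|h_+\|^2\le\frac13\|h_0\|^2$. Since $\|h\|^2\le2\|h_e\|^2$ and $\|h_0\|=\|\rho\|_*$, we obtain

$$\|\rho\|_*^2\le\|h\|^2\le\tfrac83\|\rho\|_*^2. \tag{18}$$

So the map $X:h\mapsto\rho$ is an isomorphism of $\mathcal S_s$ onto a closed subspace $\mathcal D_s$ of $L^2(e^Udx)$. Put $A=XKX^{-1}$. Theorems 1 and 2 now give the closure.

**Theorem 3.** *For every smooth $U$ and $0<s<1/2$, a slow flow is determined by its density, with the bound (18). Its momentum and momentum current are bounded linear functions of $\rho$, and the density satisfies exactly*

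$$\partial_t\rho=-A\rho. \tag{19}$$

*The operator $A$ is self-adjoint in an equivalent scalar product on $\mathcal D_s$, with spectrum in $[0,s]$. The density of any flow with initial value $h\in\mathcal H$ satisfies*

$$\|\rho(t)-e^{-tA}XE_sh\|_*\le\frac{e^{-st}}{1-2s}\|h\|.$$

## 5. Stresses and equations of movement

For any flow put $q=\nabla_vh$ and $r=(\nabla_x+\nabla_v)h$. Such mixed gradients are a standard tool of hypocoercivity [18]. Define

$$\phi_j=e^{-U}\Pi r_j,\qquad\psi_{ij}=e^{-U}\Pi(v_ir_j).$$

The functions $1,v_1,\dots,v_d$ are orthonormal for $M$, so

$$\|\phi\|_*^2+\|\psi\|_*^2\le\|r\|^2. \tag{20}$$

Integration by parts in $v$ gives

$$\rho u_j=-\partial_j\rho-\rho\,\partial_jU+\phi_j \tag{21}$$

and $\psi_{ij}=\partial_j(\rho u_i)+\rho u_i\partial_jU+J_{ij}-\rho\delta_{ij}$. Where $\rho\ne0$, eliminating $J_{ij}$ and using (21) yields

$$\sigma_{ij}=\rho\,\partial_ju_i-\rho\,\delta_{ij}+u_i\phi_j-\psi_{ij}. \tag{22}$$

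Since $\sigma$ is symmetric, the right side may be symmetrized. Thus (21) is Fick's law and (22) is the isothermal Navier-Stokes law, up to the remainders $\phi$ and $\psi$.

The first two moments of (1) are the continuity equation and

$$\partial_t(\rho u_i)+\partial_j(\rho u_iu_j-\sigma_{ij})+\rho u_i+\rho\,\partial_iU=0, \tag{23}$$

with summation over repeated indices. Where the fields are smooth and $\rho\neq0$, substituting (21) and (22) gives a Burgers equation with a source:

$$\partial_tu_i+(2u_j+\partial_jU)\partial_ju_i-\Delta u_i=\rho^{-1}\big(\phi_j\partial_ju_i-\phi_i+\partial_j(u_i\phi_j-\psi_{ij})\big). \tag{24}$$

It remains to estimate $r$. Assume that $H=\nabla^2U$ has operator norm at most $L$ everywhere. Differentiating (2) gives

$$(\partial_t+K)q=-r,\qquad(\partial_t+K)r=-r+Hq.$$

For any constant $c$, the combination $y=cq+(e^t-c)r$ then solves $(\partial_t+K)y=(e^t-c)Hq$. Duhamel's formula gives

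$$\|y(t)\|\le\|y(\tau)\|+L\int_\tau^t|e^{t'}-c|\,\|q(t')\|\,dt'. \tag{25}$$

To justify (25), first take $h(\tau)\in C_c^\infty$. The diffusion generated by $-K$ has additive noise and Lipschitz drift. Differentiating its paths with respect to the starting point gives $|\nabla h(t)|\le e^{C(t-\tau)}e^{-(t-\tau)K}|\nabla h(\tau)|$. So $q$ and $r$ are locally bounded in $\mathcal H$. Since $C_c^\infty$ is a core for $K^*$, the distributional equation for $y$ implies Duhamel's formula. Finally, $\int_\tau^\infty\|q\|^2dt\le\frac12\|h(\tau)\|^2$, so cutoff and mollification extend (25) to all data with $h(\tau),y(\tau)\in\mathcal H$.

For a general flow take $c=0$ and $\tau=0$. The Cauchy-Schwarz inequality gives

$$\|r(t)\|\le e^{-t}\|r(0)\|+\tfrac L2\|h(0)\|.$$

A slow flow exists for negative times too. By (17), $\frac d{dt}\|h\|^2\ge-\frac32\|h\|^2$, and therefore

$$\|q(t)\|\le\sqrt{3s/2}\;e^{3|t|/4}\|h(0)\|,\qquad t\le0.$$

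In (25) take $t=0$ and $c=e^\tau$, so that $y(\tau)=e^\tau q(\tau)$. Letting $\tau\to-\infty$ gives $\|r(0)\|\le4L\sqrt{3s/2}\,\|h(0)\|$. With (18) and (20), this proves the following.

**Theorem 4.** *Let $\|\nabla^2U\|\le L$. For every flow with $h(0),r(0)\in\mathcal H$, the remainders in (21), (22) and (24) satisfy*

$$\big(\|\phi\|_*^2+\|\psi\|_*^2\big)^{1/2}\le e^{-t}\|r(0)\|+\tfrac L2\|h(0)\|.$$

*For every flow in $\mathcal S_s$, at all times,*

$$\big(\|\phi\|_*^2+\|\psi\|_*^2\big)^{1/2}\le8L\sqrt s\,\|\rho\|_*. \tag{26}$$

The result of [1] is the case $U=0$, $r(0)=0$. Indeed, the modes kept there are $h=e^{i\omega\cdot(x-v)}$, for which $r=0$. The remainders vanish, and (21)–(24) become equations (11), (20), (22) and (30) of [1].

For the slow eigenvector of Section 3 we have $L=s(1-s)$ and $\|\phi\|_*=(1-s)^{-3/2}L\sqrt s\,\|\rho\|_*$. So (26) is attained within a factor of 8.

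## 6. Damping rates

Let $m_1\le m_2\le\dots$ be the min-max values of $W$. Define

$$\lambda_j=\inf\{s\in(0,\tfrac12):\ \dim\mathcal S_s\ge j\},$$

with $\lambda_j=1/2$ if the set is empty. When the spectrum is discrete, the $\lambda_j$ below $1/2$ are the eigenvalues of $K$ in $\operatorname{Re}z<1/2$, counted with multiplicity. We write

$$N(a,b)=\langle\nabla_va,\nabla_vb\rangle-s\langle a,b\rangle,\qquad N(a)=N(a,a).$$

**Upper bound for $\lambda_j$.** Suppose $\lambda_j>0$ and take $0<s<s'<\lambda_j$. Then $\dim\mathcal S_{s'}<j$. By Theorem 2, the spectrum in $\operatorname{Re}z<s'$ is finite, and we choose $s$ outside it. The operator $\Phi=\Pi R(s)$ on $\mathcal H_0$ is bounded, and self-adjoint by (5).

For $a\in\mathcal H_0$ put $g=R(s)a$ and $g_1=\Pi(vg)$. Then

$$\langle\Phi a,a\rangle=N(g)\ge(1-s)\|g_1\|^2-s\|\Phi a\|^2,$$

so that

$$(1-s)\|g_1\|^2\le\langle\Phi(1+s\Phi)a,a\rangle. \tag{27}$$

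Hence the spectrum of $\Phi$ lies in $(-\infty,-1/s]\cup[0,\infty)$. Let $\mathcal V$ be the spectral subspace of the negative part.

Suppose $a\in\mathcal V$ and $E_{s'}a=0$. Then $a(t)=e^{-tK}a=O(e^{-s't})$, and

$$2\int_0^\infty e^{2st}[a(t),a(t)]\,dt=\int_0^\infty e^{st}[a(t),a]\,dt=\langle\Phi a,a\rangle.$$

Also $2\int_0^\infty\|\nabla_va(t)\|^2dt=\|a\|^2$. Integrating (9) over $(0,\infty)$ with $\beta=s$ now gives

$$-\|a\|^2\le s\langle\Phi a,a\rangle-(1-2s)\|a\|^2.$$

So $\langle\Phi a,a\rangle\ge-2\|a\|^2$. Since $-1/s<-2$, this forces $a=0$. Thus $E_{s'}$ is injective on $\mathcal V$, and $\dim\mathcal V<j$.

Let $b\perp\mathcal V$ belong to the form domain of $W$. Take $a=(1+s\Phi)^{-1}b$, with the inverse taken on $\mathcal V^\perp$. Since $Kg=a+sg$ and $K^*b=-v\cdot\nabla b$,

$$\|b\|^2=\langle Kg,b\rangle=-\langle g_1,\nabla b\rangle.$$

By (27), $(1-s)\|g_1\|^2\le\|b\|^2/s$. Hence $\|\nabla b\|^2\ge s(1-s)\|b\|^2$, and the min-max principle gives $m_j\ge s(1-s)$. We then let $s\uparrow\lambda_j$.

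**Lower bound for $\lambda_j$.** Assume $\nabla^2U\ge-\ell$. Let $h\in\mathcal S_s$ and $g=(K-s)h$. As in the modified $L^2$ method (see [12]), we test against $w=-v\cdot\nabla\chi$, with $\chi\in C_c^\infty(\mathbb R^d)$. Parity and (5) give

$$\langle g,w\rangle=N(h_o,w)-\langle h_e,Tw\rangle,\qquad [g,h]=N(h_e)+N(h_o)-2\operatorname{Re}\langle g,h_o\rangle.$$

Combining these identities,

$$N(h_e)+2\operatorname{Re}\langle h_e,Tw\rangle-N(w)=[g,h]-N(h_o-w)+2\operatorname{Re}\langle g,h_o-w\rangle. \tag{28}$$

On odd functions $N\ge(1-s)\|\cdot\|^2$. So the right side of (28) is at most $[g,h]+\|g\|^2/(1-s)$. This is nonpositive, because (15) gives $[g,h]\le-\|g\|^2/s$.

For the left side of (28) we have

$$N(h_e)\ge(2-s)\|h_+\|^2-s\|h_0\|^2,\qquad N(w)=(1-s)\|\nabla\chi\|^2,$$

$$Tw=W\chi-(v_iv_j-\delta_{ij})\partial_i\partial_j\chi.$$

The last term has zero velocity average and squared norm $2\|\nabla^2\chi\|^2$. Minimizing over $h_+$ and using (7), we obtain

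$$2\operatorname{Re}\langle h_0,W\chi\rangle-\langle W\chi,G(W)\chi\rangle\le s\|h_0\|^2,\qquad G(m)=1-s+\frac{2(m+\ell)}{2-s}.$$

By (d), this extends to all $\chi\in D(W)$. The choice $\chi=G(W)^{-1}h_0$ gives

$$\langle WG(W)^{-1}h_0,h_0\rangle\le s\|h_0\|^2.$$

Now $m/G(m)>s$ exactly when $m>\Lambda(s)$, where

$$\Lambda(s)=s+\frac{s^3+2\ell s}{2-3s}. \tag{29}$$

So $\mathbf 1_{[0,\Lambda(s)]}(W)h_0=0$ implies $h_0=0$, and then $h=0$ by (18). Therefore

$$\dim\mathcal S_s\le\operatorname{rank}\mathbf 1_{[0,\Lambda(s)]}(W). \tag{30}$$

Letting $s\downarrow\lambda_j$ completes the comparison.

**Theorem 5.** *For every smooth $U$ and every $j$, we have $\lambda_j(1-\lambda_j)\le m_j$. If $\nabla^2U\ge-\ell$ and $\lambda_j<1/2$, then*

$$\lambda_j(1-\lambda_j)\le m_j\le\lambda_j+\frac{\lambda_j^3+2\ell\lambda_j}{2-3\lambda_j}. \tag{31}$$

In particular, $\mathcal S_s$ has at least as many dimensions as $W$ has min-max values below $s(1-s)$.

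Finally, suppose that $e^{-U}$ is integrable. Then $m_2$ is its Poincaré constant. The constants are stationary, so they lie in $\mathcal S_s$ by (16). If $\Lambda(s)<m_2$, they fill $\mathcal S_s$ by (30), and $E_sh$ is the mean of $h$. Theorem 2 then applies to functions of mean zero, and the case $\Lambda(s)=m_2$ follows by continuity. For $\ell=0$ we have $\Lambda(1/2)=3/4$, so when $m_2\ge3/4$ we may choose $s=1/2-1/t$.

**Corollary.** *Let $e^{-U}$ be integrable, $\nabla^2U\ge-\ell$, and let $h$ have mean zero. If $0<s<1/2$ and $\Lambda(s)\le m_2$, then*

$$\|e^{-tK}h\|\le\frac{e^{-st}}{1-2s}\|h\|.$$

*If $U$ is convex and $m_2\ge3/4$, then $\|e^{-tK}h\|\le\frac e2\,t\,e^{-t/2}\|h\|$ for $t>2$.*

**DISCUSSION**

Keeping only the least damped terms gives an exact macroscopic theory in every smooth potential and at every friction. In the original units, it covers all damping rates below $\alpha/2$. The constants in Theorems 1–3 depend on neither the potential nor the dimension, and continuous spectrum is allowed. The deviation from the local laws of [1] is controlled by $\sup\|\nabla^2U\|/\alpha^2$.

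The two sides of (31) have a hydrodynamic meaning. The left side is the dispersion relation of the damped isothermal Euler equations. For $\ell=0$, the right side is the damped Navier-Stokes relation $m=\lambda(1-\lambda+\nu m)$ with $\nu=2/(2-\lambda)$. As $\lambda\to0$, this viscosity tends to the value found in [1].

To compare the Corollary with [12], take unit temperature ($k=\alpha$) and a convex potential with Poincaré constant $\bar m=\alpha^2m_2$ in the original units. For all $\alpha^2\le4\bar m/3$ we obtain the exponential rate $\alpha/2$, with a prefactor linear in time. This rate is optimal, since the harmonic potential attains it. The rate in [12] behaves as $\alpha/6$ at low friction. At $\alpha^2=4\bar m/3$ our rate is $\sqrt{\bar m/3}\approx0.577\sqrt{\bar m}$, while the optimized rate in [12] is about $0.085\sqrt{\bar m}$.

The results have three limits. The operator $A$ is defined spectrally, and we do not claim that it is a differential operator. The slow part of a positive distribution is not shown to be positive. We also do not know whether the cubic term in (31) is needed.
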